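# A prime number theorem for thin hypotenuses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgain and Kontorovich showed that a thin orbit of Pythagorean triples with critical exponent near 1 has infinitely many hypotenuses with at most four prime factors. We prove that it has infinitely many prime hypotenuses, with an asymptotic formula. We also raise the exponent of distribution above 1/2.

## 1. Introduction

Let $\Gamma<\mathrm{SL}_2(\mathbb Z)$ be finitely generated, without parabolic elements, and with critical exponent $\delta$. Then $\delta<1$, and $\delta$ can be arbitrarily close to 1 [BK10]. Let $x_0\in\mathbb Z^2$ be a primitive row vector and put $\mathcal O=x_0\Gamma$. The map $(c,d)\mapsto(c^2-d^2,2cd,c^2+d^2)$ turns $\mathcal O$ into a thin orbit of Pythagorean triples. Its hypotenuses are the numbers $|u|^2$ with $u\in\mathcal O$, and only $O(N^\delta)$ of them lie below $N$.

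The best previous results known to me, for $\delta$ near 1, are as follows.

| | Exponent of distribution | Prime factors |
|---|---|---|
| Kontorovich [Ko], Kontorovich–Oh [KO] | $1/12-\varepsilon$ | at most 13 |
| Bourgain–Kontorovich [BK15] | $7/24-\varepsilon$ | at most 4 |
| Ehrman [Eh] | $5/16-\varepsilon$ | at most 4, for $\delta>0.984$ |

Prime values were known for linear forms on such orbits [BK10], but there the set of values is not thin.

There are absolute constants $\delta_0<1$ and $\eta>0$ for which the following two theorems hold. In both we assume that $\delta>\delta_0$, and that for every $q$ some $u\in\mathcal O$ has $(|u|^2,q)=1$. The second assumption is automatic when $x_0=(0,1)$.

**Theorem 1.** *There is $C=C(\mathcal O)>0$ such that*
$$\#\{u\in\mathcal O:\ |u|^2\le N,\ |u|^2\text{ is prime}\}\sim C\,\frac{N^\delta}{\log N}.$$

Write $\Gamma(q)$ for the kernel of reduction modulo $q$ in $\Gamma$.

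**Theorem 2.** *There are an even integer $B$ and a vector $x_1\in\mathcal O$ with the following property. Fix a nonzero $\Psi\ge0$ in $C_c^\infty(0,1)$, and put*
$$a_N(n)=\Psi(\sqrt{n/N})\,\#\{u\in x_1\Gamma(B):|u|^2=n\},\qquad \mathcal X=\sum_n a_N(n)\asymp N^\delta .$$
*Let $\beta$ be multiplicative, with $\beta(p)=2/(p+1)$ if $p\equiv1\pmod 4$ and $p\nmid B$, and $\beta(p)=0$ otherwise. Then*
$$\sum_{q\le N^{1/2+\eta}}\mu^2(q)\Big|\sum_{q\mid n}a_N(n)-\beta(q)\mathcal X\Big|\ll \mathcal X N^{-\eta}.$$

I have not computed $\delta_0$, so Ehrman's theorem is not superseded for $0.984<\delta\le\delta_0$.

**Method.** We factor $u=wz$ in $\mathbb Z[i]$. Every narrow sector of $\mathcal O$ is a linear image of the same set at a smaller scale. This turns Type I and Type II sums into sums of a single function $a$ over a sparse family of lattices.

A second moment over all lattices would reach the exponents $1/2-\varepsilon$ and $1/3-\varepsilon$ of Duke–Friedlander–Iwaniec [DFI]. These ranges alone cannot produce primes in a sparse sequence [FM]. We pass them by a fourth moment, for which we prove a power saving in the Gowers norm $\|a\|_{U^3}$.

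As in [BK15], we compare the thin set with the full lattice and absorb the loss by taking $\delta$ near 1. The use of self-similarity is analogous to digit truncation in Mauduit–Rivat [MR] and Spiegelhofer [Sp]. Gowers norms supply sieve information in [Sp] and in Green–Sawhney [GS].

## 2. Preliminaries

### Conventions

We identify $\mathbb Z^2$ with $\mathbb Z[i]$. Matrices act on the right. Let $M_z$ be the matrix of multiplication by $z$, and put $\mathsf k_\theta=M_{e^{i\theta}}$ and $\mathsf d_Y=\operatorname{diag}(Y,1/Y)$.

Implied constants may depend on $\Gamma$, $x_0$, $\varepsilon$, fixed exponents and smooth weights. **Exponents never depend on $\Gamma$, $x_0$ or the weights.**

A *test function* is a member of a bounded subset of $C_c^\infty$, meaning a family with common compact support and uniform bounds on each derivative. Estimates are uniform over the family. Test functions called $\Phi$ are defined on $\mathbb R^2\setminus\{0\}$.

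We use *separation of variables*: a family of test functions $\mathcal K_j$ can be written as
$$\mathcal K_j=\sum_n c_j(n)\mathcal K^{(n)},\qquad \sum_n\sup_j|c_j(n)|\ll1,$$
with test functions $\mathcal K^{(n)}$ independent of $j$. On a product domain the $\mathcal K^{(n)}$ can be taken to be products. To see this, expand in a Fourier series, multiply by a fixed cutoff, and absorb into $\mathcal K^{(n)}$ the square root of a rapidly decreasing majorant of the coefficients.

### Quoted results

Assume $\delta>5/6$.

**(A)** [KO] We have $\#\{u\in\mathcal O:|u|\le T\}\sim C_{\mathcal O}T^{2\delta}$ with $C_{\mathcal O}>0$.

**(B)** There is $B$, which we take divisible by 4, such that for all multiples $q$ of $B$:

- $\Gamma(B)$ maps onto $\{\gamma\in \mathrm{SL}_2(\mathbb Z/q):\gamma\equiv I\bmod B\}$.
- Every $L^2$ Laplace eigenfunction on $\Gamma(q)\backslash\mathbb H$ with eigenvalue below $5/36$ is $\Gamma(B)$-invariant.

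The first statement is strong approximation [MVW]. The second is Gamburd's gap [Ga], in the form for arbitrary moduli given in [BKS, §1]. By [CHH], it implies that matrix coefficients in the orthogonal complement of the $\Gamma(B)$-invariant functions in $L^2(\Gamma(q)\backslash \mathrm{SL}_2(\mathbb R))$ are $O(\|g\|^{-1/4})$ times Sobolev norms of fixed order.

**(C)** [Co, Theorem 2.1] Fix a reduced class modulo $B$ in $\mathbb Z[i]$. Let $\mathcal R\subset\{|u|\asymp T\}$ be a polar box whose sides are both $\asymp T^{49/50}$. The sum of $\log|\pi|^2$ over Gaussian primes $\pi\in\mathcal R$ in this class is $(C_B+o(1))\operatorname{area}(\mathcal R)$, uniformly in $\mathcal R$, with $C_B>0$.

We also use three standard facts.

**(LS)** (Large sieve.) Let $d\le2$, and let $|G|\le1$ be supported on $\mathbb Z^d\cap[-M,M]^d$. The set of $\vartheta$ with $|\sum G(n)e(n\cdot\vartheta)|\ge\epsilon M^d$ is covered by $O(\epsilon^{-2})$ balls of diameter $1/M$.

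**(V)** (Vinogradov's lemma.) Suppose $\|n\vartheta\|\le\rho$ for $\epsilon M$ integers $|n|\le M$, where $\rho\le\epsilon/100$ and $M\ge100/\epsilon$. Then $\|q\vartheta\|\ll\epsilon^{-O(1)}\rho/M$ for some $1\le q\ll\epsilon^{-O(1)}$.

**(BSG)** (Balog–Szemerédi–Gowers [Go].) If a finite subset $S$ of an abelian group has at least $\epsilon|S|^3$ additive quadruples, then some $S'\subset S$ has $|S'|\gg\epsilon^{O(1)}|S|$ and $|S'-S'|\ll\epsilon^{-O(1)}|S'|$.

### Normalisation

The orbit $\mathcal O$ is a finite disjoint union of $\Gamma(B)$-orbits. Those on which $(|u|^2,B)>1$ contain $O(1)$ vectors of prime norm, and by hypothesis at least one orbit is not of this kind. We may therefore replace $\Gamma$ by $\Gamma(B)$ and assume $(|x_0|^2,B)=1$.

Put $f=1_{\mathcal O}$ and
$$\sigma(u)=c_B\,1_{u\text{ primitive}}\,1_{u\equiv x_0\bmod B},$$
where $c_B$ makes the mean value of $\sigma$ equal to 1. Both $f$ and $\sigma$ are $\Gamma$-invariant.

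For a periodic set $E$, let $\bar\sigma(E)$ be the mean value of $\sigma1_E$. If $B\mid q$, then by (B) the group $\Gamma$ is transitive on the primitive classes modulo $q$ that reduce to $x_0$ modulo $B$. The measure $\bar\sigma$ is the uniform probability measure on these classes.

Let $\sigma_D$ be obtained from $\sigma$ by replacing $1_{u\text{ primitive}}$ with $\sum_{d\le D,\ u\in d\mathbb Z^2}\mu(d)$. Then
$$\sum_{0<|u|\le X}|\sigma(u)-\sigma_D(u)|\ll X^2/D.\tag{1}$$

Since $\Gamma$ has no parabolic elements, an element $\gamma\in\Gamma$ is determined by $x_0\gamma$, or by any one of its rows or columns. Also $\Gamma$ is convex cocompact, so geodesics between points of $\Gamma i$ stay within a bounded distance of $\Gamma i$. In matrix terms:

> $(*)$ If $\gamma=\mathsf k\,\mathsf d_{Y'}\mathsf k'\in\Gamma$ with $\mathsf k,\mathsf k'$ rotations, and $1\le Y\ll Y'$, then some $\omega\in\Gamma$ equals $g\,\mathsf d_Y\mathsf k'$ with $\|g\|\ll1$.

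It follows that $|x_0\gamma|\asymp\|\gamma\|$. Indeed, if $|x_0\gamma|=\rho Y'$ with $\rho<1$, then taking $Y=Y'\sqrt\rho$ gives $1\le|x_0\gamma\omega^{-1}|\ll\sqrt\rho$.

**Lemma 3.** *There is an absolute $c_1\in(0,1)$ such that, if $E$ is periodic modulo $q$ and $\Phi$ is smooth and supported in a fixed annulus, then*
$$\sum_{v\in E}f(v)\Phi(v/X)=\bar\sigma(E)\sum_vf(v)\Phi(v/X)+O(q^3\|\Phi\|_{C^1}X^{2-c_1}).$$

*Proof* (following [BKS]). We may assume $B\mid q$ and $\|\Phi\|_{C^1}=1$. Let $h(g)$ be $\Phi(x_0g/X)$, smoothly cut off to $\|g\|\ll X$ without changing its values on $\Gamma$. Let $\psi\ge0$ be a bump function of mass 1 and radius $\rho$ at the identity.

For a coset $C\in\Gamma/\Gamma(q)$, put $\psi_C(g)=\sum_{\gamma\in C}\psi(\gamma g)$. With $\pi$ the right regular representation, unfolding gives
$$\int h(g^{-1})\langle\pi(g)\psi_C,\psi_{\Gamma(q)}\rangle\,dg=\sum_{\gamma\in C}\iint h(g_2^{-1}\gamma g_1)\psi(g_1)\psi(g_2)\,dg_1dg_2=\sum_{\gamma\in C}h(\gamma)+O(\rho X^2).$$
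Each $\psi_C-\psi_{C'}$ is orthogonal to the $\Gamma$-invariant functions. By (B), the sums over two cosets differ by $O(\rho X^2+\rho^{-O(1)}X^{7/4})$. Take $\rho$ to be a small negative power of $X$, and sum over the at most $q^3$ cosets with $x_0C\subset E$. ∎

**Lemma 4.** *Let $1\le H\le X$. Suppose $\varphi\ll1$ and $\nabla\varphi\ll1/H$, and that $\varphi$ is supported in $\{|u|\asymp X\}$ and in a disc of radius $O(H)$. If $E$ is a residue class modulo an integer, then*
$$\sum_{u\in E}\sigma(u)\varphi(u)=\bar\sigma(E)\int\varphi+O(X^{1+\varepsilon}).$$
*If $E=z\mathbb Z[i]$ with $0<|z|\le X$, the same holds with error $O(X^{1+\varepsilon}/|z|)$.*

*Proof.* Detect primitivity by Möbius inversion. The term indexed by $d$ is empty or is a sum over a coset of a square lattice of side $s_d\ge d$. That sum equals $s_d^{-2}\int\varphi+O(1+H/s_d)$, and it vanishes unless $d\ll X$. So the total error is $\ll\sum_d\min(X/d,X^2/d^2)$.

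If $E=z\mathbb Z[i]$, the sum vanishes unless $s_d\ll X$, and $s_d\ge|z|d/(d,|z|^2)$. The error is then $\ll\sum_d\min(X/s_d,X^2/s_d^2)\ll X^{1+\varepsilon}/|z|$. ∎

## 3. Self-similarity and the model

Let $T=XY$ with $X$ and $Y$ large. Take a smooth partition of unity $\chi_j$ in the variable $\arg u$, adapted to arcs of length $\asymp Y^{-2}$ with equally spaced centres $\theta_j$. Keep only those $j$ for which $\theta_j=\arg u+O(Y^{-2})$ for some $u\in\mathcal O$ with $|u|\asymp T$.

If such a $u$ equals $x_0\mathsf k\,\mathsf d_{Y'}\mathsf k'$, its argument agrees with the angle of $\pm\mathsf k'$ up to $O(T^{-2})$. Also $\mathsf d_Y\mathsf k_\theta\mathsf d_Y^{-1}$ is bounded when $\sin\theta\ll Y^{-2}$. Hence $(*)$ provides elements
$$\omega_j=g_j\,\mathsf d_Y\,\mathsf k_{\theta_j}\in\Gamma,\qquad\|g_j\|\ll1.\tag{2}$$
The matrix $\omega_j$ determines $\theta_j$ modulo $\pi$ up to $O(Y^{-2})$. So any one of its rows or columns determines $j$ up to $O(1)$ choices.

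If $u=Xx\omega_j$ and $xg_j=(x_1,x_2)$, then $u=Te^{i\theta_j}(x_1+ix_2Y^{-2})$. On the region $|u|\asymp T$, $\arg u-\theta_j\ll Y^{-2}$, we have $x_1\asymp1$, $x_2\ll1$ and
$$\big(\log|u/T|,\ Y^2(\arg u-\theta_j)\big)=(\log x_1,\ x_2/x_1)+O(Y^{-4}).\tag{3}$$
As a function of $x$, the left side is a diffeomorphism, and it and its inverse have bounded derivatives of every order. Since $f(v\omega_j)=f(v)$, for each test function $\Phi$ there are test functions $\Phi_j$ such that, for every function $b$,
$$\sum_u f(u)\Phi(u/T)b(u)=\sum_j\sum_vf(v)\Phi_j(v/X)\,b(v\omega_j).\tag{4}$$

Fix a nonzero $\Psi\ge0$ in $C_c^\infty(0,\infty)$, and an even $\phi\ge0$ in $C_c^\infty(-1,1)$ with $\int\phi=1$. Put $f_T(u)=f(u)\Psi(|u|/T)$ and
$$m_{K,R}(u)=\frac{KR}{|u|^2}\sum_{u'}f_T(u')\,\phi\big(R\log|u'/u|\big)\,\phi\big(K\arg(u'/u)\big).$$
Our model for $f_T$ is the bounded function
$$f^\sharp=\sigma\,m_{R_0,R_0},\qquad R_0=T^{1/100}.$$

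A *remainder at scale $(X,R)$* is a function of the form
$$a(v)=\Phi(v/X)\Big(f(v)\int\Upsilon-\frac{\sigma(v)}{H^{2}}\sum_{h\in\mathbb Z^2}\Upsilon(h/H)f(v+h)\Big),\qquad H=X/R,$$
where $\Phi$ and $\Upsilon$ are test functions, the latter on $\mathbb R^2$. It is bounded and supported on primitive vectors.

**Lemma 5.** *Let $T=XY$ and $K=RY^2$, where $R\le X$ and $R,Y$ are large. Then $m_{K,R}\ll1$, and there are remainders $a_n$ at scale $(X,R)$ such that*
$$(f_T-\sigma m_{K,R})(u)=\sum_n\sum_jc_j(n)\,a_n(u\omega_j^{-1})+O(1/R),\qquad\sum_n\sup_j|c_j(n)|\ll1.$$
*The left side may also be multiplied by $\psi(|u|/T)$, with $\psi$ a test function. The $a_n$ can then be chosen independent of $\psi$, with the supremum taken over $j$ and $\psi$.*

*Proof.* For $u=Xx\omega_j$ and $u'=X(x+y/R)\omega_j$, put
$$\mathcal K_j(x,y)=\chi_j(u)\,\frac{T^2}{|u|^2}\,\Psi(|u'|/T)\,\phi\big(R\log|u'/u|\big)\,\phi\big(K\arg(u'/u)\big).$$
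By the properties of the diffeomorphism in (3), these are test functions. Since $KR=T^2/H^2$, for $u=v\omega_j$ we have
$$\chi_j(u)m_{K,R}(u)=H^{-2}\sum_h\mathcal K_j(v/X,h/H)f(v+h).$$
In particular $m_{K,R}\ll1$. Moreover $\int\mathcal K_j(v/X,y)\,dy=\chi_j(u)\big(\Psi(|u|/T)+O(1/R)\big)$. Now separate variables in $\mathcal K_j$, or in $\psi(|u|/T)\mathcal K_j$. ∎

## 4. Remainders are Gowers uniform

In this section $0<\kappa\le1/10$ is fixed, and remainders have scale $(X,R)$ with $X^\kappa\le R\le X^{1/10}$.

We prove power savings by contradiction. Write $A\gtrsim A'$ for $A\ge X^{-o(1)}A'$ along a sequence with $X\to\infty$. If no saving depending only on $\kappa$ exists, then there is a sequence of groups, weights and scales along which the normalised quantity is $\gtrsim1$. We may take the scales so large that all constants depending on the groups and weights are $X^{o(1)}$.

**Lemma 6.** *Let $a$ be a remainder, and let $X=JY$ with $J,Y$ fixed positive powers of $X$. Suppose $|b|\le1$ and $|\sum_v a(v)b(v)|\gtrsim X^2$. Then there are $\vartheta'\in\mathbb Q^2$ with denominator $\lesssim1$, and a function $|G|\le1$ supported on $|n|\ll J$, with the following property. For $\gtrsim Y^2$ integer vectors $y\ll Y$ there is $x_y\in\mathbb Z^2$ such that*
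$$\Big|\sum_nG(n)\,e(n\vartheta'\cdot y)\,b(x_y+ny)\Big|\gtrsim J.$$

*Proof.* By (1), we may replace $\sigma$ by $\sigma_D$ for a suitable $D\lesssim1$. The function $\sigma_D$ is a combination of additive characters with denominators at most $BD$, and its coefficients have absolute sum $O(D)$. By pigeonholing, there are $h$, $\vartheta'$ and a test function $\Phi$ with
$$\Big|\sum_vf(v)\Phi(v/X)b_1(v)\Big|\gtrsim X^2,\qquad b_1(v)=e(\vartheta'\cdot v)b(v-h).$$
Apply (4) with $(X,J)$ in place of $(T,X)$, and separate variables. For a single test function $\Phi'$ we obtain
$$\sum_j\Big|\sum_vf(v)\Phi'(v/J)b_1(v\omega_j)\Big|\gtrsim J^2Y^2.$$
Write $v=(n,n')$ and fix $n'$ by pigeonholing. Let $G(n)$ be a normalised multiple of $f(v)\Phi'(v/J)$, and take $y=(1,0)\omega_j$. Each $y$ arises from $O(1)$ indices $j$. ∎

**Lemma 7.** *There is $c_2=c_2(\kappa)\in(0,1)$ such that every remainder satisfies $\sum_va(v)e(\vartheta\cdot v)\ll X^{2-c_2}$, uniformly in $\vartheta\in\mathbb R^2$.*

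*Proof.* Suppose the sum is $\gtrsim X^2$ in modulus. Apply Lemma 6 with $J=Y=\sqrt X$. By (LS), the numbers $(\vartheta+\vartheta')\cdot y$ lie in a single arc of length $1/J$ for $\gtrsim Y^2$ vectors $y\ll Y$. Fix either coordinate of $y$, take differences, and apply (V). This gives $\vartheta=r/q+\zeta$ with $r\in\mathbb Z^2$, $q\lesssim1$ and $|\zeta|\lesssim1/X$.

Put $\Phi_1(x)=\Phi(x)e(X\zeta\cdot x)$, so that $\|\Phi_1\|_{C^1}\lesssim1$. Let $E$ be a class modulo $q$. Each of the two terms in the definition of $a$ contributes to $\sum_{v\in E}a(v)e(\zeta\cdot v)$ the main term
$$\bar\sigma(E)\Big(\int\Upsilon\Big)\sum_vf(v)\Phi_1(v/X),$$
with opposite signs. For the first term this is Lemma 3. For the second, replace $\Phi_1(v/X)$ by $\Phi_1((v+h)/X)$, and apply Lemma 4 with $v+h$ fixed.

The errors total $\lesssim X^{2-c_1}+X^2/R+R^2X^{1+\varepsilon}$. Summing over the $q^2$ classes gives a contradiction. ∎

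Let $P$ be prime and $\mathbb G=\mathbb F_P^2$, with dual group $\widehat{\mathbb G}=(P^{-1}\mathbb Z/\mathbb Z)^2$. For $a:\mathbb G\to\mathbb C$, write $\hat a(\xi)=\mathbb E_xa(x)e(-\xi\cdot x)$ and $\Delta_ha(x)=a(x+h)\overline{a(x)}$. Then
$$\|a\|_{U^3}^8=\mathbb E\,\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}a(x)=\mathbb E_x\,\overline{a(x)}\,\mathcal Da(x),$$
where
$$\mathcal Da(x)=\mathbb E_{h_1,h_2}\big(\mathbb E\,\Delta_{h_1}\Delta_{h_2}a\big)\,a(x+h_1)\,a(x+h_2)\,\overline{a(x+h_1+h_2)}.$$

The next proposition holds for arbitrary bounded functions. In its proof, Step 1 is a dual–difference interchange in the style of Peluse–Prendiville [PP], Step 2 is due to Gowers [Go], and Step 5 uses the symmetry argument of Green–Tao [GT].

**Proposition 8.** *Fix $0<\tau<1$. Let $P=X^{1+o(1)}$, $J=P^{\tau+o(1)}$ and $Y=P^{1-\tau+o(1)}$. Let $|a|\le1$ on $\mathbb G$, and let $|G|\le1$ be supported on $[-J,J]$. Suppose that for $\gtrsim Y^2$ integer vectors $|y|\le Y$ there are $x_y\in\mathbb G$ and $\vartheta_y\in\mathbb R$ with*
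$$\Big|\sum_nG(n)e(n\vartheta_y)\,\mathcal Da(x_y+ny)\Big|\gtrsim J.$$
*Then $\|\hat a\|_\infty\gtrsim J^{-2}$.*

*Proof.* For $s=(y,\xi)$ and $s'=(y',\xi')$ in $\mathbb Z^2\times\widehat{\mathbb G}$, define elements of $\mathbb R/\mathbb Z$ by
$$Q(s)=\xi\cdot y,\qquad\langle s,s'\rangle=\xi\cdot y'+\xi'\cdot y.$$

*Step 1: frequencies on which $Q$ is nearly constant.* Apply Cauchy–Schwarz in $(h_1,h_2)$, and then van der Corput's inequality in $n$ with a sufficiently large range $X^{o(1)}$ of shifts. For each $y$ we obtain $1\le l\lesssim1$ such that, with $b=\Delta_{ly}a$ and $x_n=x_y+ny$,
$$\Big|\sum_n\Delta_lG(n)\,\mathbb E_{h_1,h_2}\,b(x_n+h_1)b(x_n+h_2)\overline{b(x_n+h_1+h_2)}\Big|\gtrsim J.$$
The average equals $\sum_\xi|\hat b(\xi)|^2\hat b(\xi)e(\xi\cdot x_n)$, and $\sum_\xi|\hat b(\xi)|^2\le1$. So some $\xi$ satisfies both $|\hat b(\xi)|\gtrsim1$ and $|\sum_n\Delta_lG(n)e(n\xi\cdot y)|\gtrsim J$.

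Fix $l$ by pigeonholing, apply (LS) to $\Delta_lG$, and put $\lambda(y,\xi)=|\widehat{\Delta_{ly}a}(\xi)|$. We obtain $\epsilon\gtrsim1$ and a set $S$ of $\gtrsim Y^2$ pairs $(y,\xi)$ with distinct $y$, such that $\lambda\ge\epsilon$ on $S$ and $Q(S)$ lies in an arc of length $1/J$. We may assume $\epsilon\to0$.

*Step 2: additive structure.* Choose unimodular $c(s)$ with $c(s)\widehat{\Delta_{ly}a}(\xi)=\lambda(s)$. For every nonempty $S'\subset S$, Cauchy–Schwarz in $x$ gives
$$\epsilon^2\le\mathbb E_{s,s'\in S'}\,c(s)\overline{c(s')}\ \mathbb E_x\,a(x+ly)\overline{a(x+ly')}\,e(-(\xi-\xi')\cdot x).\tag{5}$$
The inner average has modulus $\lambda(s-s')$, and $\sum_{|y|\le2Y}\sum_\xi\lambda(y,\xi)^2\ll Y^2$. Take $S'=S$ and apply Cauchy–Schwarz in $s-s'$. This shows that $S$ has $\gg\epsilon^4|S|^4/Y^2\gtrsim|S|^3$ additive quadruples. By (BSG) we may pass to a subset and assume $|S-S|\lesssim|S|$.

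*Step 3: a large set on which a multiple of the pairing nearly vanishes.* Let $N_k$ count the *cubes* $(s_0;d_1,\dots,d_k)$, meaning tuples with $s_0+\sum_{i\in I}d_i\in S$ for all $I\subset\{1,\dots,k\}$. We have $N_0=|S|$, and Cauchy–Schwarz gives $N_{k+1}\ge N_k^2/|S-S|^k$. Thus $N_k\gtrsim|S|^{k+1}$ for each fixed $k$, and hence also for some $k\le\log P$ tending to infinity sufficiently slowly. Fix this $k$.

In every cube, for $i\ne j$,
$$\langle d_i,d_j\rangle=Q(s_0+d_i+d_j)-Q(s_0+d_i)-Q(s_0+d_j)+Q(s_0)=O(1/J).$$
Put $L=\lceil P^{4/k}\rceil\lesssim1$. There are more than $P^4$ sums $\sum n_id_i$ with $0\le n_i\le L$, and they lie in a set of size $O((kLY)^2P^2)=o(P^4)$. So every cube satisfies a nontrivial relation $\sum n_id_i=0$ with $|n_i|\le L$.

By symmetry and pigeonholing, $\gtrsim|S|^{k+1}$ cubes satisfy such a relation with $n_k$ equal to one fixed $n\in[1,L]$. There are at most $|S|^k$ choices of $(s_0;d_1,\dots,d_{k-1})$. Fix one that admits a set $U$ of $\gtrsim Y^2$ values of $d_k$.

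Then $s_0+U\subset S$. For $d\in U$, the element $nd$ is a combination of $d_1,\dots,d_{k-1}$ with coefficients at most $L$ in modulus. Hence
$$n\langle d,d'\rangle=O(\rho)\quad\text{for all }d,d'\in U,\qquad \rho=kL/J.\tag{6}$$

*Step 4: removing the multiplier $n$.* As $(d,e)$ ranges over $U^2$, the $\mathbb Z^2$-component of $d+ne$ takes $O(n^2Y^2)$ values. So there are $y^*$ and $U_1\subset U$, with $|U_1|\gtrsim Y^2$, such that each $d\in U_1$ satisfies $d+ne_d=(y^*,\zeta_d)$ for some $e_d\in U$. By (6), for $d\in U_1$ and $d'=(y',\xi')\in U$,
$$\langle d,d'\rangle=\zeta_d\cdot y'+\xi'\cdot y^*+O(\rho).$$
Multiply by $n$ and use (6) again. Since $n\rho\to0$,
$$\Big|\sum_{d'\in U}e(n\xi'\cdot y^*)\,e(n\zeta_d\cdot y')\Big|\ge|U|/2.$$
By (LS), the points $n\zeta_d$ lie in $\lesssim1$ balls of diameter $1/Y$. Since $n\lesssim1$, so do the points $\zeta_d$. Pass to $U_2\subset U_1$, with $|U_2|\gtrsim Y^2$, on which $\zeta_d$ stays within $\epsilon^3/(lY)$ of a point $\zeta^*$. Then
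$$l\langle d,d'\rangle=l(\zeta^*\cdot y'+\xi'\cdot y^*)+o(\epsilon^2)\qquad(d,d'\in U_2).\tag{7}$$
The main term depends only on $d'$.

*Step 5: conclusion.* Use (5) with $S'=s_0+U_2$. Substitute $x=x'-ly-ly'$ and fix $x'$ by pigeonholing. The only factor depending jointly on $s$ and $s'$ is $e(l\xi\cdot y'-l\xi'\cdot y)$.

Translation by $s_0$ changes this factor only by functions of one variable. So from now on write $d=(y,\xi)$ and $d'=(y',\xi')$ for elements of $U_2$. We have $\xi\cdot y'-\xi'\cdot y=2\xi\cdot y'-\langle d,d'\rangle$. By (7), there are functions $c',c''$ bounded by 1 with
$$\big|\mathbb E_{d,d'\in U_2}\,c'(d)c''(d')\,e(2l\xi\cdot y')\big|\ge\epsilon^2/2.$$

Let $\xi^*$ be the most frequent second component in $U_2$, and let $M$ be its multiplicity. Since $2l$ is invertible modulo $P$, Cauchy–Schwarz and Parseval give $\epsilon^4/4\le MP^2/|U_2|^2$. Thus $M\gtrsim Y^4/P^2$.

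Let $\xi_1$ be $\xi^*$ plus the second component of $s_0$. Then $|\widehat{\Delta_ha}(\xi_1)|\ge\epsilon$ for $M$ values of $h\in\mathbb G$, and therefore
$$J^{-4}\lesssim\frac{\epsilon^2M}{P^2}\le\mathbb E_h|\widehat{\Delta_ha}(\xi_1)|^2=\sum_\xi|\hat a(\xi)|^2|\hat a(\xi+\xi_1)|^2\le\|\hat a\|_\infty^2.\qquad∎$$

**Proposition 9.** *There is $c_3=c_3(\kappa)>0$ with the following property. Let $a$ be a remainder, and let $P\asymp X$ be a prime with $\operatorname{supp}a\subset(-P/2,P/2)^2$. Then $\|a\|_{U^3(\mathbb G)}\ll X^{-c_3}$.*

*Proof.* Normalise so that $|a|\le1$, and suppose $\|a\|_{U^3}\gtrsim1$. Apply Lemma 6 with $b=\overline{\mathcal Da}$ and $J=X^{c_2/4}$. After conjugating, and enlarging $J$ and $Y$ by constant factors, Proposition 8 gives $\|\hat a\|_\infty\gtrsim X^{-c_2/2}$. This contradicts Lemma 7. ∎

## 5. The fourth moment

Let $ZW\asymp T$. For a function $F$ on $\mathbb Z[i]$, define
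$$S_{\rm I}(F)=\sum_{|z|\asymp Z}\Big|\sum_w\psi(|w|/W)F(wz)\Big|,\qquad S_{\rm II}(F)=\Big|\sum_{|z|\asymp Z}\sum_{|w|\asymp W}\alpha_w\alpha'_zF(wz)\Big|.$$
Here $\psi$ is a test function on $(0,\infty)$, and $|\alpha_w|,|\alpha'_z|\le1$. Our functions $F$ are supported on primitive vectors, so we may restrict to primitive $w$ and $z$.

In this section and the next, we fix $0<\tau\le1/10$ and $0<\kappa\le\tau/10$. We put $\nu=\min(\tau c_3(\kappa)/9,\,1/100)$ and take
$$T^\tau\le Z\le T^{3/5},\quad R=T^\kappa,\quad V=T^\nu,\quad X=ZV,\quad Y=T/X,\quad K=RY^2.\tag{8}$$
By Proposition 9, remainders at scale $(X,R)$ satisfy $\|a\|_{U^3}\ll V^{-9}$.

For $r\in\{1,2\}$, let $\mathcal T_r$ be the set of tuples $(z_i,j_i)_{i\le r}$ with $z_i$ primitive and $|z_i|\asymp Z$. When $r=2$ we also require
$$\theta_{j_1}-\arg z_1\equiv\theta_{j_2}-\arg z_2+O(Y^{-2})\pmod\pi.\tag{9}$$
Thus $|\mathcal T_r|\ll Z^{2r}Y^2$.

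**Lemma 10.** *Let $a_1=a$ be a remainder at scale $(X,R)$, and let $a_2=\bar a$. Then*
$$\sum_{\mathcal T_r}\Big|\sum_{w\in\mathbb Z^2}\prod_{i\le r}a_i(wM_{z_i}\omega_{j_i}^{-1})\Big|\ll T^\varepsilon Z^{2r}Y^2V\,(1+Z^r/Y)^{1/2}.$$

*Proof. Reduction.* For each tuple put $A_i=\gamma M_{z_i}\omega_{j_i}^{-1}$, where $\gamma\in\mathrm{SL}_2(\mathbb Z)$ is chosen so that the rows of $A_1$ form a reduced lattice basis. Split dyadically, so that these rows have lengths $\asymp L_1$ and $\asymp L_2$, with $L_1\le L_2$ and $L_1L_2\asymp Z^2$.

When $r=2$, the matrix $A_1^{-1}A_2=\omega_{j_1}M_{z_2/z_1}\omega_{j_2}^{-1}$ is bounded, by (2) and (9). So every $A_i$ lies in a box $\mathcal B$ of $O(Z^4)$ integer matrices with rows $O(L_1)$ and $O(L_2)$.

Substitute $w=v\gamma$. If $a(vA_1)\ne0$, then $v$ is primitive and its coordinates are $O(X/L_1)$ and $O(X/L_2)$. Let $\mathcal V$ be the set of such $v$. If $X/L_2$ is small, then $\mathcal V\subset\{\pm(1,0)\}$, and the trivial bound $O(|\mathcal T_r|)$ suffices. Otherwise $|\mathcal V|\ll V^2$. The inner sum is
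$$E(\mathbf A)=\sum_{v\in\mathcal V}\prod_{i\le r}a_i(vA_i).$$

*The fourth moment over all matrices.* We claim that
$$\sum_{\mathbf A\in\mathcal B^r}|E(\mathbf A)|^4\ll Z^{4r}V^4.\tag{10}$$
The left side is at most $\sum_{v_1,\dots,v_4\in\mathcal V}|C(v_1,\dots,v_4)|^r$, where
$$C(v_1,\dots,v_4)=\sum_{A\in\mathcal B}a(v_1A)a(v_2A)\overline{a(v_3A)a(v_4A)}.$$
There are $O(V^4)$ quadruples in which every vector is parallel to another. For these we use $C\ll Z^4$.

For the rest, suppose for instance that $v_1$ is parallel to none of the others. Choose a prime $P\asymp X$ so that every $vA$ lies in $(-P/2,P/2)^2$. The determinants $\det(v_1,v_i)\ll V^2$ are nonzero modulo $P$.

Expand $1_{\mathcal B}$ in additive characters of $M_2(\mathbb F_P)$. The coefficients have absolute sum $O(\log^4P)$, and each character has the form $e(\xi_1\cdot v_1A)\,e(\xi_2\cdot v_2A)$.

For $i=2,3,4$, choose a column $n_i$ over $\mathbb F_P$ with $v_in_i=0$ and $v_1n_i=1$. Shift $A$ by $\sum_in_ih_i$, with $h_i\in\mathbb G$. The $i$-th factor is then independent of $h_i$, while $v_1A$ is shifted by $h_2+h_3+h_4$. Three applications of Cauchy–Schwarz, and the invariance of the $U^3$ norm under linear phases, give
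$$C\ll P^4(\log P)^4\|a\|_{U^3}\ll Z^4V^{-4}.$$
This proves (10).

*Multiplicities.* Let $n(\mathbf A)$ be the number of tuples giving $\mathbf A$. We claim that
$$\sum_{\mathbf A}n(\mathbf A)^2\ll T^\varepsilon(Z^{2r}Y^2+Y^4).\tag{11}$$
Since $\det A_i=|z_i|^2$, each $\mathbf A$ allows $O(T^\varepsilon)$ choices of the $z_i$. By Cauchy–Schwarz, it suffices to count pairs of tuples $(z_i,j_i)$ and $(z_i,j_i')$ with the same $z_i$ and the same $\mathbf A$. For such a pair there is $\gamma_0\in\mathrm{SL}_2(\mathbb Z)$ with
$$\omega_{j_i'}^{-1}\omega_{j_i}=M_{z_i}^{-1}\gamma_0M_{z_i}\qquad(i\le r).$$
Every integer matrix acts on $\mathbb C$ as $u\mapsto(b'u+b\bar u)/2$ with $b',b\in\mathbb Z[i]$. Let $b_i$ be the coefficient $b$ of the left side, and let $b_0$ be that of $\gamma_0$. The identity gives $b_i\bar z_i=b_0z_i$. Since $z_i$ is primitive, $\gcd(z_i,\bar z_i)$ divides 2. Hence $z_i\mid2b_i$ and $\bar z_i\mid2b_0$.

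Choose $(j_1,j_1')$ first; this determines $b_1$.

- If $b_1=0$, then $\omega_{j_1'}^{-1}\omega_{j_1}$ is one of four rotations. There are $O(Y^2)$ such pairs, and $O(Z^{2r})$ choices of the $z_i$.
- Each of the other $O(Y^4)$ pairs allows $O(T^\varepsilon)$ values of $z_1$. Each of these determines $b_0\ne0$, which leaves $O(T^\varepsilon)$ values of $z_2$.

In both cases (9) leaves $O(1)$ choices of $j_2$ and $j_2'$. This proves (11).

Finally, Hölder's inequality gives $\sum n|E|\le(\sum n)^{1/2}(\sum n^2)^{1/4}(\sum|E|^4)^{1/4}$, and the lemma follows. ∎

**Proposition 11.** *With the parameters (8),*
$$S_{\rm I}(f_T-\sigma m_{K,R})\ll T^{2+\varepsilon}\big(R^{-1}+V^{-1}+(Z^2/TV)^{1/2}\big),$$
$$S_{\rm II}(f_T-\sigma m_{K,R})\ll T^{2+\varepsilon}\big(R^{-1}+V^{-1/2}+(Z^3/TV)^{1/4}\big).$$

*Proof.* Apply Lemma 5, whose error term contributes $O(T^2/R)$. In the Type I case, include the weight $\psi(|u|/(|z|W))$ in that lemma. The first bound is then Lemma 10 with $r=1$, because $T=ZVY$.

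For Type II, it remains to bound
$$S=\sum_{|w|\asymp W}\Big|\sum_{z,j}\alpha'_zc_j\,a(wM_z\omega_j^{-1})\Big|,\qquad|c_j|\le1.$$
Divide the $w$ into sectors of angle $\asymp Y^{-2}$. By (2), in the sector centred at $\theta$ only pairs with $\theta_j-\arg z\equiv\theta+O(Y^{-2})\pmod\pi$ contribute. Impose this restriction and apply Cauchy–Schwarz. Then, for each sector, extend the sum over $w$ to all of $\mathbb Z^2$ by positivity.

On expanding the square, each tuple of $\mathcal T_2$ occurs $O(1)$ times. Lemma 10 gives
$$S^2\ll T^\varepsilon W^2Z^4Y^2V(1+Z^2/Y)^{1/2}\ll T^{4+\varepsilon}\big(V^{-1}+(Z^3/TV)^{1/2}\big).\qquad∎$$

## 6. Changing the resolution of the model

The function $m_{K,R}$ depends on $Z$, so we must compare it with the fixed model. For $k\in\mathbb Z$ and $t\in\mathbb R$, put
$$\Xi_{k,t}(u)=e^{ik\arg u}|u|^{it},\qquad \mathcal F(k,t)=\sum_uf_T(u)\overline{\Xi_{k,t}(u)}.$$
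The following decay estimate is in the spirit of [BD].

**Lemma 12.** *Fix $\rho>0$. If $|k|+|t|\ge T^\rho$ and $(1+|k|)(1+|t|)^3\le T^{2-\rho}$, then $\mathcal F(k,t)\ll T^{2-\rho/80}$.*

*Proof.* In this proof only, put
$$\Delta=T^{\rho/10},\quad Y^2=\max(|k|/\Delta,|t|),\quad X=T/Y,\quad k'=k/Y^2,\quad\lambda=|t|+|k'|.$$
The hypotheses give $Y\ge\Delta$, $\Delta\le\lambda\ll Y^2$ and $\lambda\ll X/\Delta$.

Let $\varphi(x_1,x_2)=t\log x_1+k'x_2/x_1$. By (3) and (4), there are unimodular $c_j$ with
$$\mathcal F(k,t)=\sum_vf(v)\sum_jc_j\Phi_j(v/X)e^{-i\varphi(vg_j/X)}+O(T^2/\Delta).$$
Apply Cauchy–Schwarz in $v$, and replace the resulting smooth sums by integrals. This gives
$$|\mathcal F(k,t)|^2\ll X^4\sum_{j,j'}|I_{j,j'}|+\frac{T^4}{\Delta},\qquad I_{j,j'}=\int\overline{\Phi_j(x)}\Phi_{j'}(x)\,e^{i\varphi(xg_j)-i\varphi(xg_{j'})}dx.$$

Let $r$ be the lower left entry of $g_j^{-1}g_{j'}$. It is the determinant of the first columns of $g_j$ and $g_{j'}$. If $|r|\le\Delta^{-1/4}$, then by (2) the first column of $\omega_{j'}$ lies in a rectangle of size $O(Y)\times O(Y\Delta^{-1/4})$ determined by $j$. So there are $O(Y^4\Delta^{-1/4})$ such pairs.

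For the other pairs, write $xg_j=(x_1,x_2)$ and $xg_{j'}=(x_1',x_2')$. Fix $x_1$ and change variable from $x_2$ to $s=\log(x_1'/x_1)\ll1$. The Jacobian is $x_1e^s/|r|$, and the remaining amplitude has bounded variation. Since $\det g_j^{-1}g_{j'}=1$, the phase becomes
$$(2k'/r)\cosh s-ts+\text{constant}.$$
If $|t|$ exceeds a large multiple of $|k'/r|$, use the first derivative test. Otherwise use the second derivative test. In both cases $I_{j,j'}\ll|r|^{-1}\lambda^{-1/2}\le\Delta^{-1/4}$. Hence $|\mathcal F(k,t)|^2\ll T^4\Delta^{-1/4}$. ∎

**Proposition 13.** *Let $n=\lceil2/\tau\rceil$ and $\kappa=\tau/(400n)$. With the parameters (8), we have $S_{\rm II}(\sigma m_{K,R}-f^\sharp)\ll T^{2-c}$ for some $c=c(\tau)>0$.*

*Proof.* Put $m=m_{K,R}-m_{R_0,R_0}$, which is bounded. Restrict $\alpha_w$ to primitive $w$. By (1), we may replace $\sigma$ by $\sigma_D$ at a cost $O(T^{2+\varepsilon}/D)$. Splitting $w$ and $z$ into classes modulo $Bd$, for each $d\le D$, removes $\sigma_D$ and produces $O(D^5)$ sums. Since $D$ can be a small power of $T$, it suffices to obtain a power saving for $S_{\rm II}(m)$.

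Let $\hat\phi(s)=\int\phi(x)e^{-isx}dx$. The Fourier transform of $|u|^2m(u)$ in the variables $(\arg u,\log|u|)$ is
$$\mathcal G(k,t)=\mathcal F(k,t)\big(\hat\phi(k/K)\hat\phi(t/R)-\hat\phi(k/R_0)\hat\phi(t/R_0)\big).$$
By Plancherel, $\|\mathcal G\|_2\ll T^2$. By Fourier inversion, $S_{\rm II}(m)\ll\sum_k\int|\mathcal G\,A\,A'|\,dt$, where
$$A=\sum_{|w|\asymp W}\alpha_w|w|^{-2}\Xi_{k,t}(w),\qquad A'=\sum_{|z|\asymp Z}\alpha'_z|z|^{-2}\Xi_{k,t}(z).$$
Since $\hat\phi$ decays rapidly, we may restrict to the two regions
$$\Omega_1=\{|k|,|t|\le T^{1/10}\},\qquad\Omega_2=\{T^{1/10}<|k|\le KR,\ |t|\le R^2\}.$$
Here $KR\ll R^2W^2=o(T^2)$.

The points $\log w$ with $|w|\asymp M$ are $\gg1/M$ apart. So the large sieve gives
$$\sum_{|k|\le M}\int_{|t|\le M}\Big|\sum_{|w|\asymp M}c_w\Xi_{k,t}(w)\Big|^2dt\ll M^2\sum|c_w|^2.\tag{12}$$
Apply this to $(A')^n$ with $M=Z^n\ge T^2$. The divisor bound gives $\|A'\|_{L^{2n}(\Omega_i)}\ll T^\varepsilon$. By Hölder's inequality, the contribution of $\Omega_i$ is therefore
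$$\ll T^{2+\varepsilon}\,\|A\|_{L^2(\Omega_i)}\,\big(T^{-2}\sup_{\Omega_i}|\mathcal G|\big)^{1/n}.$$

On $\Omega_1$, (12) gives $\|A\|_2\ll1$. If $|k|+|t|\le R^{1/2}$, the factor multiplying $\mathcal F$ in $\mathcal G$ is $O(R^{-1/2})$. Otherwise Lemma 12 applies with $\rho=\kappa/2$. So $\mathcal G\ll T^{2-\kappa/160}$ on $\Omega_1$.

On $\Omega_2$, Lemma 12 applies with $\rho=\tau$, so $\mathcal G\ll T^{2-\tau/80}$. The arguments of the primitive $w$ are $\gg W^{-2}$ apart. The large sieve in $k$, for each $t$, then gives
$$\|A\|_{L^2(\Omega_2)}^2\ll R^2(1+KR/W^2)\ll R^4.$$
The contribution is $\ll T^{2+\varepsilon+2\kappa-\tau/(80n)}$, which saves a power by the choice of $\kappa$. ∎

## 7. Proofs of the theorems

**Proposition 14.** *There are absolute constants $\eta_1\in(0,1/100)$ and $c>0$ such that*
$$S_{\rm I}(f_T-f^\sharp)\ll T^{2-c}\qquad\text{for }Z\le T^{1/2+\eta_1}.$$
*For each $\tau\in(0,1/10]$ there is $c(\tau)>0$ such that*
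$$S_{\rm II}(f_T-f^\sharp)\ll T^{2-c(\tau)}\qquad\text{for }T^\tau\le Z\le T^{1/3}\log T.$$

*Proof.* The Type II bound follows from Propositions 11 and 13.

For Type I, take $\tau=c_1/20$, take $\kappa$ as in Proposition 13, and put $\eta_1=\nu/4$. A Type I sum is a special Type II sum. So the same two propositions cover the range $T^\tau\le Z\le T^{1/2+\eta_1}$.

For the remaining range, let $z$ be primitive and put $\psi_z(u)=\psi(|u|/(|z|W))$. In the definition of $m_{R_0,R_0}$, the kernel attached to each $u'$ has integral 1 in $u$. Applying Lemma 4 to each kernel, with $H=T/R_0$, gives
$$\sum_{z\mid u}f^\sharp(u)\psi_z(u)=\bar\sigma(z\mathbb Z[i])\sum_uf_T(u)\psi_z(u)+O\Big(\frac{T^2}{R_0|z|^2}+\frac{R_0^2T^{1+\varepsilon}}{|z|}\Big).\tag{13}$$
Summed over $|z|\le T^{3/5}$, the errors are $O(T^{2+\varepsilon}/R_0)$.

By Lemma 3 with $q=|z|^2$, the sum $\sum_{z\mid u}f_T(u)\psi_z(u)$ has the same main term. For $Z\le T^\tau$ these errors total $O(Z^8T^{2-c_1})=O(T^{2-c_1/2})$. ∎

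**Proof of Theorem 2.** Let $N=T^2$ and let $q$ be squarefree. If $\beta(q)=0$, then no $u\in\mathcal O$ has $q\mid|u|^2$.

Otherwise there are $\prod_{p\mid q}2$ ideals $(z)$ of norm $q$. A primitive $u$ with $q\mid|u|^2$ lies in exactly one of them. Each has $\bar\sigma(z\mathbb Z[i])=\prod_{p\mid q}(p+1)^{-1}$, so these densities sum to $\beta(q)$.

Split dyadically in $|z|\le T^{1/2+\eta_1}$, and choose $\psi$ so that $\psi_z=1$ on the supports of $f_T$ and $f^\sharp$. By Proposition 14 and (13), the total error over $q\le N^{1/2+\eta_1}$ is $O(T^{2-c})$ for an absolute $c>0$. By (A), $\mathcal X\asymp T^{2\delta}$. The theorem follows if $\delta_0\ge\max(5/6,1-c/4)$ and $\eta\le\min(\eta_1,c/4)$. ∎

**Proof of Theorem 1.** Let $\Lambda$ be the von Mangoldt function on ideals of $\mathbb Z[i]$. On ideals of norm at most $x\asymp T^2$, Heath-Brown's identity [HB] reads
$$\Lambda=\sum_{r=1}^4(-1)^{r-1}\binom4r\,\mu_0^{*r}*1^{*(r-1)}*\log\mathrm N,\qquad\mu_0=\mu\,1_{\mathrm N\le x^{1/4}}.$$
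Insert this into $\sum_u\Lambda(u)(f_T-f^\sharp)(u)$ and use a smooth dyadic partition. We obtain $O(\log^8T)$ sums, each with at most eight variables of moduli $\asymp Z_i$, where $\prod Z_i\asymp T$. The variables weighted by $\mu_0$ have $Z_i\ll T^{1/4}$, and the others have smooth weights. There are two cases.

- Some $Z_i\ge T^{1/2-\eta_1/2}$. Then the Type I bound of Proposition 14 applies.
- Some subproduct of the $Z_i$ lies in $[T^{\eta_1/2},T^{1/3}\log T]$. Then the Type II bound applies.

One of these always occurs. Otherwise the $Z_i$ below $T^{\eta_1/2}$ have product below $T^{\eta_1/2}$. All the others exceed $T^{1/3}\log T$, so there are at most two of them. This gives $\prod Z_i\le T^{1-\eta_1/2}$, a contradiction.

The coefficients are $O(T^\varepsilon)$ by the divisor bound. Hence, for an absolute $c>0$,
$$\sum_u\Lambda(u)f_T(u)=\sum_u\Lambda(u)f^\sharp(u)+O(T^{2-c}).$$

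Each kernel in $m_{R_0,R_0}$ has integral 1 and varies on the scale $T^{99/100}$. Subdivide its support into boxes as in (C). Inert primes and higher prime powers have total weight $O(T^{1+\varepsilon})$, which is negligible compared with the area of one box. Therefore
$$\sum_u\Lambda(u)f^\sharp(u)=(c_BC_B+o(1))\sum_uf_T(u).$$
If $\delta>1-c/4$, then (A) shows that the error $O(T^{2-c})$ is of smaller order. So, for every $\Psi$ as in §3,
$$\sum_{u\in\mathcal O}\Lambda(u)\Psi(|u|/T)\sim c_BC_B\sum_{u\in\mathcal O}\Psi(|u|/T).$$

Approximate the indicator of a dyadic interval from above and below, use (A), and sum over dyadic intervals. This gives
$$\sum_{u\in\mathcal O,\ |u|^2\le N}\Lambda(u)\sim c_BC_BC_{\mathcal O}N^\delta.$$
Higher prime powers contribute $O(N^{1/2+\varepsilon})$, and a primitive $u$ is a Gaussian prime exactly when $|u|^2$ is prime. Partial summation gives the theorem for the normalised orbit. Adding the finitely many $\Gamma(B)$-orbits from §2 completes the proof. ∎
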